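\documentclass[11pt]{amsart}
\usepackage{amscd,amssymb}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\vv}{\mathbf v}
\newcommand{\one}{\mathbf 1}
\def\Hom{{\rm Hom}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\PGL{{\rm PGL}}
\def\Ind{{\rm Ind}}
\def\Tr{{\rm Tr}}
\def\Nm{{\rm Nm}}
\def\sgn{{\rm sgn}}

\title[A cubic theta lift]{A cubic theta lift to $G_2$ \\ and the conjecture of Gross}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a lift from $\PGL_2$ to $G_2$ over $\Q$ by restricting the minimal representation of the triple cover of $G_2$ over $\Q(\sqrt{-3})$. We show that the Fourier coefficients of the lift are toric periods against cubic characters. We deduce the formula conjectured by Gross, which relates Fourier coefficients of level one modular forms on $G_2$ to central values of $L$-functions twisted by cubic fields.
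\end{abstract}

\maketitle

\section{\bf Introduction}

Let $G$ be the split group of type $G_2$ over $\Q$, let $H=\PGL_2$, and let $L=\Q(\sqrt{-3})$. The subject of this paper is the lifting indicated by the dotted arrow in
\[
\xymatrix@R=14pt{
&\widetilde G(\A_L)\ar[d]^{\rm restriction}\\
H(\A)\ar@{.>}[r]&G(\A)
}
\]
where $\widetilde G$ is the triple cover of $G$. For a cuspidal representation $\tau$ of $H$, Arthur's conjectures predict square-integrable representations of $G$ with standard $L$-function
\begin{equation}\label{E:std}
L(s,\tau,{\rm Ad})\,L(s+\tfrac12,\tau)\,L(s-\tfrac12,\tau).
\end{equation}
They form the long root A-packet of $\tau$. When $\tau$ is holomorphic of level one, the packet should contain a modular form on $G$ in the sense of Gan--Gross--Savin \cite{GGS}. The Fourier coefficients of such a form are indexed by totally real cubic rings. Gross conjectured in 2000 that their squares are central $L$-values (see \cite{BHLS2}).

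For an \'etale cubic algebra $E$, let $\mathcal O_E$ be its maximal order and $D_E$ its discriminant. Let $V_E$ be the two-dimensional Artin representation with $\zeta_E(s)=\zeta(s)L(s,V_E)$. Our first theorem is the formula of Gross.

\begin{thm}\label{T:gross}
Let $\tau$ be generated by a cuspidal eigenform of weight $2k$ for $\SL_2(\Z)$. There is a cuspidal modular form $\mathcal F$ on $G$, of weight $k$ and level one, with the following properties.
\vskip 5pt
\noindent (i) At every prime, the Hecke algebra acts on $\mathcal F$ by the character prescribed by \eqref{E:std}.
\vskip 5pt
\noindent (ii) For every totally real \'etale cubic algebra $E$,
\[
|c_{\mathcal O_E}(\mathcal F)|^2=D_E^{\,k-1/2}\,L(\tfrac12,\tau\otimes V_E).
\]
\end{thm}

The form $\mathcal F$ is nonzero as soon as one of these values is nonzero, for example when $L(\frac12,\tau)\neq0$. We do not prove that a nonzero value exists for every $\tau$.

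The analogue of (ii) for Eisenstein series, away from finitely many primes, is due to Jiang--Rallis \cite{JR} and Xiong \cite{Xi}. For cusp forms, the closest earlier work is that of Baki\'c--Horawa--Li-Huerta--Sweeting \cite{BHLS1,BHLS2}. They construct long root packets and prove a version of Gross's conjecture when $\tau$ is dihedral, by lifting from ${\rm PU}_3$. No form of level one is dihedral. The trace formula has recently been applied to packets of $G_2$ by Takanashi \cite{Ta1,Ta2}, but it does not evaluate Fourier coefficients.

The obstacle is the lack of a dual pair. The correspondences of Gan--Savin \cite{GS1} account for every irreducible representation of $p$-adic $G_2$, and they lead to its local Langlands correspondence \cite{GS2}. However, none of them starts from $\PGL_2$, and the lift from $\widetilde{\SL}_2$ in \cite{GG} produces the short root packets. We use instead the minimal representation $\Omega$ of $\widetilde G(\A_L)$, constructed by Savin \cite{Sa} and Ginzburg--Rallis--Soudry \cite{GRS}. The cover splits over $G(\A)$, and the forms in $\Omega$ restrict to square-integrable functions. Let $\Theta(\tau)$ be their projection to the near equivalence class given by \eqref{E:std}.

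Write $V_E=\Ind_K^{\Q}\chi$, where $K$ is the discriminant algebra of $E$. Then $\chi$ is a character, of order dividing $3$, of the torus $T=K^\times/\Q^\times\subset H$.

\begin{thm}\label{T:period}
Let $\tau$ be any non-dihedral cuspidal representation of $H(\A)$, and let $E$ be an \'etale cubic algebra. Then $\Theta(\tau)$ has a nonzero Fourier coefficient attached to $E$ if and only if $\tau$ has a nonzero $(T,\chi)$-period.
\end{thm}

This follows from an exact identity, Theorem \ref{T:identity}. By Waldspurger's theorem \cite{Wd}, the period is nonzero precisely when it is so locally and $L(\frac12,\tau\otimes V_E)\ne0$. Here are three special cases of our results.
\vskip 5pt
\noindent (a) Taking $E=\Q^3$, we see that the long root class of a non-dihedral $\tau$ occurs in the discrete spectrum whenever $L(\frac12,\tau)\ne0$.
\vskip 5pt
\noindent (b) For $E=\Q\times K$, the value in Theorem \ref{T:gross} is $L(\frac12,\tau)$ times a quadratic twist, as in the theory of half-integral weight.
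\vskip 5pt
\noindent (c) For a cyclic cubic field $E$, that value is $|L(\frac12,\tau\otimes\chi_E)|^2$, where $\chi_E$ is a cubic Dirichlet character.
\vskip 10pt

We end the introduction with the idea of the proof. A principle stressed in \cite{GS1} is that a theta lift exchanges periods on the two groups. Here $H$ does not act on $\Omega$, so the exchange has to be made by comparing two explicit sums. The model is Kohnen's proof \cite{Ko} of Waldspurger's formula, in the form given to it by Gross--Kohnen--Zagier \cite{GKZ} and Jacquet \cite{Ja}. There, a Fourier coefficient of one Poincar\'e series and a cycle integral of another are expanded in the same Sali\'e sums.

In our case the first Poincar\'e series is replaced by a form in $\Omega$. Its Fourier coefficients along $G$ are sums over $r\in\Q^\times$ of local oscillatory integrals with a cubic phase. The critical points of the phase are the ways of writing a binary cubic form as a cube plus its conjugate, so they are given by Cardano's formula. The metaplectic cocycle contributes the cubic Hilbert symbol of Cardano's radicand, and this is the character $\chi$. The fundamental lemma then rests on the identity of Duke--Iwaniec \cite{DI}, which Mao--Rallis \cite{MR} used for the cubic Shimura lift.

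This comparison requires exact computations only at almost all primes. To control the remaining primes, including $2$ and $3$, we apply it to the continuous spectrum, where both sides are known. Passing local information from Eisenstein series to cusp forms in this way is an idea of Ikeda \cite{Ik}.

\section{\bf The Group $G_2$}

Throughout, $v$ is a place of $\Q$ and $F=\Q_v$. We use the standard character $\psi$ of $\Q\backslash\A$ and self-dual additive measures.

\subsection{\bf Parabolic subgroups.}
Let $\alpha$ and $\beta$ be the short and long simple roots, and let $\beta_0=3\alpha+2\beta$. Let $P=MN$ be the Heisenberg parabolic. Then $M\cong\GL_2$ acts on the center $Z$ of $N$ by $\det$, and $\delta_P=|\det|^3$.

Write $\vv=(a,b,c,d)$ for the form $ax^3+3bx^2y+3cxy^2+dy^3$, and put $\langle\vv,\vv'\rangle=ad'-3bc'+3cb'-da'$. We parametrize $N$ so that
\[
n(\vv,z)\,n(\vv',z')=n(\vv+\vv',z+z'+\tfrac12\langle\vv,\vv'\rangle),
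\]
with $a,b,c,d$ corresponding to the roots $\beta$, $\alpha+\beta$, $2\alpha+\beta$, $3\alpha+\beta$. Put $n(\vv)=n(\vv,0)$, and
\[
X=\{n(a,b,0,0)\},\qquad Y=\{n((0,0,c,d),z)\}.
\]
The abelian group $Y$ is normal in the other maximal parabolic, whose derived group we call $J$.

A cubic form $f$ defines the character $\psi_f(n(\vv,z))=\psi(\langle f,\vv\rangle)$ and the Fourier coefficient
\[
a_f(\varphi)=\int_{N(\Q)\backslash N(\A)}\varphi(n)\overline{\psi_f(n)}\,dn .
\]
For $m\in M$, define $f^m$ by $\psi_{f^m}(n)=\psi_f(mnm^{-1})$. The discriminant satisfies $D(f^m)=\det(m)^2D(f)$. The $M(\Q)$-orbits with $D\neq0$ correspond to \'etale cubic algebras \cite{GGS}. Each orbit contains a \emph{normal form}
\[
f=(1,0,A,B),\qquad AB\ne0,\qquad D=-27(4A^3+B^2).
\]

\subsection{\bf Degenerate principal series.}\label{SS:dps}
For a character $\mu$ of $F^\times$, let $I(\mu)=\Ind_P^G(\mu\circ\det)$, and let $i(\mu)$ be the principal series of $H$ induced from $\mu$. Induction is normalized, and we write $I(s)$ for $I(|\cdot|^s)$. Let $w_0$ be the reflection in $\beta_0$. If $D(f)\neq0$, the Jacquet integral
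\[
\mathcal J_f(\phi)=\int_{N(F)}\phi(w_0n)\overline{\psi_f(n)}\,dn
\]
is entire in $\mu$ and is a basis of $\Hom_N(I(\mu),\psi_f)$. For $F=\R$, see \cite{W2}. For $F=\Q_p$, this follows by Bruhat theory from the next remark, which holds over any field. The stabilizer in $N$ of a point of $P\backslash G$ outside the open cell contains a $P$-conjugate of the root groups of $2\alpha+\beta$ and $3\alpha+\beta$. Hence $\psi_f$ is nontrivial on it when $f$ has no repeated factor.

For unramified $\mu$, let $\iota$ send the Satake parameter of $i(\mu)$ to that of $I(\mu)$. In the standard representation, the latter has eigenvalues
\[
\mu(p)^{\pm1}p^{\pm1/2},\qquad\mu(p)^{\pm2},\qquad1 .
\]
Looking at the largest ones, we see that $\iota$ is injective on generic unitary parameters. Let $L^2_\tau$ be the closed span of the discrete automorphic representations of $G$ with parameter $\iota(\tau_p)$ for almost all $p$.

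\subsection{\bf Modular forms.}
We recall the following from \cite{GW,W2,GGS}. The quaternionic discrete series $\pi_k$ has infinitesimal character $\rho+(k-2)\beta_0$ and lowest $K$-type ${\rm Sym}^{2k}\boxtimes1$. It embeds in $I(\sgn^k|\cdot|^{k-1/2})$. The space $\Hom_N(\pi_k,\psi_f)$ is zero if $D(f)<0$. If $D(f)>0$, it has a basis $\lambda_f$, normalized so that
\begin{equation}\label{E:lambda}
\lambda_f\circ m=\pm|\det m|^{k+1}\lambda_{f^m}\qquad(m\in M(\R)).
\end{equation}
A modular form of weight $k$ and level one is an equivariant map $\mathcal F$ from $\pi_k$ to the automorphic forms fixed by $G(\widehat\Z)$. Its coefficients are defined by $a_f\circ\mathcal F=c_f(\mathcal F)\lambda_f$. If $f$ is an integral form, then $|c_f(\mathcal F)|$ depends only on the cubic ring of $f$.

\section{\bf The Cubic Theta Representation}

\subsection{\bf The triple cover.}
Let $\delta=\sqrt{-3}$, $L_v=L\otimes F$ and $\psi_L=\psi\circ\Tr$. Let $(x,y)$ denote the product of the cubic Hilbert symbols at the places of $L$ over $v$. Since $(\bar x,\bar y)=(x,y)^{-1}$, the symbol is trivial on $F^\times\times F^\times$. By Steinberg's presentation, the triple cover of $G(\A_L)$ therefore splits over $G(\A)$, compatibly with its splittings over rational points and over unipotent subgroups.

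We write $(t,a,b)$ for the character
\[
n(\vv,z)\longmapsto\psi_L\bigl(tz+\langle(a,b,0,0),\vv\rangle\bigr)
\]
of $Y$. The long root $\SL_2\subset J$ acts on $(t,a)$ by its standard representation and fixes $b$. We need the following result of \cite{Sa,GRS}.

\begin{prop}\label{P:theta}
There is an irreducible genuine residual representation $\Omega$ of $\widetilde G(\A_L)$ with these properties.
\vskip 5pt
\noindent (i) It is supported on the Borel subgroup, with the single normalized exponent $-\omega_\alpha-\frac13\omega_\beta$.
\vskip 5pt
\noindent (ii) At each finite place of $L$ it is minimal. That is, its coinvariants for the character $(t,a,b)$ of $Y$ have dimension one when $(t,a)\neq(0,0)$, and for $t=0$ the group $N$ acts on this line by $\psi_{\vv}$, where $\vv=(a,b,b^2/a,b^3/a^2)$.
\end{prop}

Every nonzero $\vv$ is $\SL_2$-conjugate to one with $a\neq0$. So the $(N,\psi_\vv)$-coinvariants vanish unless $\vv$ is a multiple of a cube. In particular, the coinvariants for $(0,0,b)$ vanish when $b\ne0$.

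We work with smooth vectors, write $\Omega=\otimes_v\Omega_v$ over the places of $\Q$, and denote by $\theta=\theta_\Phi$ the automorphic form attached to $\Phi\in\Omega$. By (i) and \cite[I.4.1]{MW}, $\theta$ and its derivatives are bounded on a Siegel set of $G(\A)$ by multiples of the character
\begin{equation}\label{E:growth}
2\cdot\tfrac23\omega_\beta=\rho-\alpha-\tfrac13\beta .
\end{equation}
Thus they are square-integrable on $G(\Q)\backslash G(\A)$, and their integrals against unitary Eisenstein series converge absolutely. Let $\theta_\tau$ be the projection of $\theta$ to $L^2_\tau$. These functions make up $\Theta(\tau)$.

\subsection{\bf The Schr\"odinger model.}
By Proposition \ref{P:theta}(ii), the Fourier coefficient of $\Omega$ for the character $(1,0,0)$ of $Y(\A_L)$ is a product of local functionals $\ell$. We normalize these so that $\ell(\Phi^0)=1$ on the spherical vector $\Phi^0$ for almost all $v$.

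Let $x_\beta(s)=n(s,0,0,0)$. In the cover, put $w(s)=x_\beta(s)x_{-\beta}(-1/s)x_\beta(s)$ and $h(s)=w(s)w(-1)$. We normalize the symbol so that $h(s)h(s')=(s,s')h(ss')$ on $\Omega_v$. For $t\in L_v^\times$, set
\[
\Phi(t,a,b)=\ell\bigl(h(t)\,n(a/t,b/t,0,0)\,\Phi\bigr).
\]
This functional transforms under $Y(L_v)$ by $(t,a,b)$. The group $X$ acts by translating $(a,b)$.

\begin{lemma}\label{L:model}
For $t,a\in L_v^\times$, we have
\[
\Phi(t,a,b)=(t,a)\,\psi_L\Bigl(\frac{b^3}{at}\Bigr)\,\Phi^\sharp(t,a,b),
\]
where
\[
\Phi^\sharp(t,a,b)=\ell\bigl(w(a)x_\alpha(\pm b/a)x_{-\beta}(t/a)\Phi\bigr)
\]
extends smoothly to $t=0$. For $\Phi=\Phi^0$, it equals $1$ when $a$ is a unit and $t,b$ are integral.
\end{lemma}

\begin{proof}
Write $x_\beta(a/t)=w(a/t)x_\beta(-a/t)x_{-\beta}(t/a)$, and move $w(a/t)$ to the left of $n(0,b/t,0,0)$. Since $h(t)w(a/t)=(t,a)w(a)$, we get
\[
\Phi(t,a,b)=(t,a)\,\ell\bigl(w(a)x_\alpha(\pm b/a)\,x_\beta(-a/t)\,x_{-\beta}(t/a)\Phi\bigr).
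\]
The functional $\ell\circ w(a)x_\alpha(\pm b/a)$ has $Y$-character $(0,a,b)$, so $N$ acts on it by $\psi_\vv$ as in Proposition \ref{P:theta}(ii). This also holds at infinity, because the global coefficient for $(0,1,0)$ is invariant under $X(L)$ and under $X$ at all finite places. Hence $x_\beta(-a/t)$ contributes $\psi_L(b^3/at)$.
\end{proof}

At infinity, moderate growth and $Y$-equivariance show that $\Phi(t,\cdot,\cdot)$ is a Schwartz function. They also show that $\Phi^\sharp$ and its derivatives decrease rapidly on the region $|a|\ge\frac12$.

\section{\bf Orbital Integrals}

\subsection{\bf Orbital integrals for $G$.}
The characters of $Z(L_v)$ trivial on $Z(F)$ are the $t=\delta r$ with $r\in F$. For $r\neq0$ and any cubic form $f=(f_0,f_1,f_2,f_3)$ over $F$, define
\begin{align}\label{E:O}
O(f,r;\Phi)&=|r|\int_{X(F)}\ell\bigl(h(t)\,x\,n(f/2t)\Phi\bigr)\,dx\\
&=|r|\int_{F^2}\Phi\bigl(t,\tfrac12f_0+tx_1,\tfrac12f_1+tx_2\bigr)\,\psi(f_3x_1-3f_2x_2)\,dx_1dx_2.\notag
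\end{align}
This is a nonzero functional which transforms by $t$ under $Z(L_v)$ and by $\psi_f$ under $N(F)$. For finite $v$ it is the only such functional up to a scalar, because $N(F)/Z(F)$ is Lagrangian for $\psi_L(t\langle\,,\rangle)$. We have
\begin{equation}\label{E:M}
O(f,r;m\Phi)=|\det m|^2\,O(f^m,r\det m;\Phi)\qquad(m\in M(F)).
\end{equation}
It suffices to check this for $f=0$. For $m=h(y)$ it is a change of variables, since $(\delta r,y)=1$. For $m\in\SL_2(\Q_p)$ it follows from uniqueness. For $m\in\SL_2(\R)$ it follows by density, since the product of the local functionals at $r=1$ is invariant under $\SL_2(\Q)$.

From now until \S\ref{SS:general}, $f=(1,0,A,B)$ is a normal form over $\Q$ with algebra $E$. Put
\[
\Delta=D/324=-(4A^3+B^2)/12,\qquad a(x)=\tfrac12(1+\delta x).
\]
Lemma \ref{L:model} gives
\begin{equation}\label{E:osc}
O(f,r;\Phi)=|2r|^{-1}\int_{F^2}(\delta r,a(x))\,\Phi^\sharp(\delta r,a(x),\delta y)\,\psi\bigl(S(x,y)/r\bigr)\,dx\,dy,
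\end{equation}
with the phase
\[
S(x,y)=-\frac{12y^3}{1+3x^2}-3Ay+\frac{Bx}{2}.
\]
A point $(x,y)$ is critical exactly when $\Tr(a,b,b^2/a,b^3/a^2)=f$ for $a=a(x)$ and $b=\delta y$. Solving, we find one critical point for each $e\in F$ with $e^2=\Delta$:
\begin{equation}\label{E:crit}
x_e=-\frac{B}{6e},\quad y_e=\frac{A^2}{6e},\quad S(x_e,y_e)=e,\quad \det{\rm Hess}\,S=-\Bigl(\frac{6A}{1+3x_e^2}\Bigr)^2 .
\end{equation}
In particular the Hessian is a split form, and $2e\,a(x_e)=e-\delta B/6$. Since $A\ne0$, every multiple of a cube with trace $f$ has invertible first coordinate, so it is one of these. Put
\[
\kappa_e(r)=(r,e-\delta B/6)\,\psi(e/r).
\]
Let $\mathcal S_v$ be the space of functions on $F^\times$ of the form
\[
\xi_0(r)+\sum_{e\in F,\ e^2=\Delta}\xi_e(r)\kappa_e(r).
\]
Here $\xi_0$ and the $\xi_e$ are Schwartz functions on $F$, and $\xi_0$ vanishes to infinite order at $0$. We call $c_e=\xi_e(0)$ the germ coefficients.

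\subsection{\bf Orbital integrals for $H$.}
In $H$, put
\[
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad d(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad w_H=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad t_x=\begin{pmatrix}x&\Delta\\1&x\end{pmatrix},
\]
and let $U=\{u(x)\}$. Let $K=\Q[\sqrt\Delta]$ be the \'etale discriminant algebra, and $\eta$ its quadratic character. Embed $T$ in $H$ by $x+\sqrt\Delta\mapsto t_x$, and give $T(F)$ the measure $L(1,\eta_v)\,dx/|x^2-\Delta|$.

Define $\chi$ on $\A_K^\times$ as the cubic Hilbert symbol with $\sqrt\Delta+\delta B/6$, taken in $K\otimes L$. It is trivial on $K^\times\A^\times$. The element $\sqrt\Delta+\delta B/6$ equals $\delta^3/9$ times Cardano's radicand $\frac12(-B\pm\sqrt{B^2+4A^3})$. By Kummer theory, $V_E=\Ind_K^\Q\chi$.

Let $W$ be a Schwartz function on $H(F)$ modulo $U$, with $W(u(x)g)=\psi(x)W(g)$. Put
\[
O_H(r;W)=\int_{T(F)}W(d(1/r)t)\chi(t)\,dt .
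\]
We say that $\Phi$ and $W$ \emph{match} if $O(f,\cdot\,;\Phi)=O_H(\cdot\,;W)$.

\begin{prop}\label{P:transfer}
Every $\Phi\in\Omega_v$ matches some $W$. Every $W$ of compact support modulo $U$ matches some $\Phi$.
\end{prop}

\begin{proof}
We begin with $H$. One has
\begin{equation}\label{E:bruhat}
d(1/r)\,t_x=u(x/r)\,d\bigl((x^2-\Delta)/r\bigr)\,w_H\,u(x).
\end{equation}
Hence $\gamma_e(r)=u(-e/r)d(1/r)t_{e+r}=u(1)d(2e+r)w_Hu(e+r)$ extends to $r=0$. The group $U\times T$ acts freely on $H$, and $H(F)$ is covered by the charts $U\cdot\{d(1/r)\}\cdot T$ and $U\cdot\{\gamma_e(r)\}\cdot T$. On the chart of $e$,
\begin{equation}\label{E:Hgerm}
O_H(r;W)=\kappa_e(r)\,(2e+r,e+\delta B/6)\int_{T(F)}W(\gamma_e(r)t)\chi(t)\,dt .
\end{equation}
By a partition of unity, the functions $O_H(\cdot\,;W)$ are exactly the elements of $\mathcal S_v$.

Next we show that $O(f,\cdot\,;\Phi)\in\mathcal S_v$. For $F=\R$ we have $|a(x)|\ge\frac12$, and this is the method of stationary phase applied to \eqref{E:osc} and \eqref{E:crit}.

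For $F=\Q_p$, write $\Phi=\Phi'+\sum_e\Phi_e$, where $\Phi_e$ is the part of $\Phi$ with $Y$-spectrum in a small neighborhood of $(0,a(x_e),\delta y_e)$. Stationary phase applies to $\Phi_e$. The vector $\Phi'$ vanishes in the $(N(L_v),\psi_\vv)$-coinvariants for every $\vv$ of trace $f$. So it is a finite sum of vectors $z\Phi''-\Phi''$ and $n\Phi''-\psi_f(n)\Phi''$, with $z\in Z(L_v)$ and $n\in N(F)$. Its orbital integral therefore vanishes for small $r$.

In both cases the germ coefficients are
\begin{equation}\label{E:Ggerm}
c_e=(\delta,a(x_e))\,\Bigl|\frac{1+3x_e^2}{12A}\Bigr|\,\Phi^\sharp(0,a(x_e),\delta y_e).
\end{equation}
These are nonzero functionals with distinct $Y$-characters. Convolution along $Z(L_v)$ multiplies $O(f,r;\Phi)$ by an arbitrary Schwartz function of $r$, and $O(f,r;\cdot)\neq0$ for each $r$. The second assertion follows.
\end{proof}

\section{\bf The Fundamental Lemma}

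In this section $F=\Q_p$, where $p$ is \emph{good}. This means that $p$ is large enough, that $A$, $B$ and $\Delta$ are units, and that $\ell(\Phi^0)=1$.

For $m\ge0$, let $W_m$ be the spherical function supported on $Ud(p^m)H(\Z_p)$ with $W_m(d(p^m))=1$. If $m=0$ or $\chi_p=1$, then \eqref{E:bruhat} gives
\begin{equation}\label{E:salie}
O_H(r;W_m)=\begin{cases}0&\text{if }|r|>p^m,\\1&\text{if }|r|=p^m,\\ \sum_e\kappa_e(r)&\text{if }|r|<p^m.\end{cases}
\end{equation}

\subsection{\bf A cubic sum.}
Let $\mathfrak k=\mathcal O_L/p$, and let $\psi_1$ be a nontrivial character of $\F_p$. Let $\varrho$ be a character of order $3$ of $\mathfrak k^\times/\F_p^\times$. The next identity is due to Duke--Iwaniec \cite{DI} for $p\equiv1\bmod 3$; see \cite{BEH} for $p\equiv2\bmod3$.

\begin{lemma}\label{L:DI}
For $A,C\in\F_p^\times$,
\[
\sum_{y\in\F_p}\psi_1(Cy^3-3Ay)=\sum_{z\in\mathfrak k,\ \Nm z=A^3/C}\varrho(z)\psi_1(\Tr z).
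\]
\end{lemma}

\begin{proof}
Let $\mathfrak k'$ be the other \'etale quadratic algebra over $\F_p$. Each element of $\F_p$ is the trace of exactly two elements of $\mathfrak k\sqcup\mathfrak k'$ of a given nonzero norm. If $y=\Tr\,\zeta$ and $\Nm\,\zeta=A/C$, then $Cy^3-3Ay=\Tr(C\zeta^3)$. An element $z$ of norm $A^3/C$ has the form $C\zeta^3$ in one way in $\mathfrak k'$, and in $1+\varrho(z)+\varrho(\bar z)$ ways in $\mathfrak k$. The terms without $\varrho$ add up to $\sum_{x\in\F_p}\psi_1(x)=0$. The others give the right side.
\end{proof}

\subsection{\bf The unit element.}

\begin{prop}\label{P:unit}
The vector $\Phi^0$ matches $W_0$.
\end{prop}

\begin{proof}
The function $\Phi^0(t,a,b)$ is supported on integral triples, and equals $1$ there if $t$ is a unit. This settles $|r|\ge1$.

Let $|r|\le p^{-2}$. Project $\Phi^0$ to its part with $t\in p^2\mathcal O_L$. This part is a sum of eigenvectors for the elements $n(\vv')$ with $p\vv'$ integral. The eigencharacters are indexed by cubic forms $\vv$ over $\mathfrak k$. Each $\vv$ which contributes is a multiple of a cube. Indeed, at each place over $p$ we may use $\SL_2$-invariance to assume that its first coordinate is a unit, and then read off the claim from Lemma \ref{L:model}. Only the $\vv$ of trace $f$ contribute to $O(f,r;\Phi^0)$, and their first coordinates are units. So we may restrict \eqref{E:osc} to the integral $(x,y)$ with $a(x)$ a unit, where $\Phi^\sharp=1$. The critical points \eqref{E:crit} are nondegenerate modulo $p$, and the integral is $\sum_e\kappa_e(r)$.

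Finally let $|r|=p^{-1}$. Put $\psi_1(x)=\psi(x/r)$ and $\varrho(a)=(\delta r,a)$. The points where $a=a(x)$ is a unit contribute
\[
p^{-1}\sum_{x,y\in\F_p,\ \Nm a\ne0}\varrho(a)\,\psi_1\Bigl(-\frac{3y^3}{\Nm\,a}-3Ay+\frac{Bx}2\Bigr).
\]
Apply Lemma \ref{L:DI}, replace $z$ by $z\bar a$, and write $z=z_0+z_1\delta$. The sum becomes
\[
p^{-1}\sum_{\Nm z=-A^3/3}\varrho(z)\sum_{x:\ 1+3x^2\neq0}\psi_1\bigl(z_0+(3z_1+B/2)x\bigr).
\]
If $x$ runs over all of $\F_p$, only $z=e-\delta B/6$ survives, and the result is $\sum_e\kappa_e(r)$. This finishes the proof when $p$ is inert in $L$.

When $p$ splits, there are two values $\pm x_0$ with $1+3x_0^2=0$. The terms added to complete the sum are $\psi_1(\pm Bx_0/2)$ times Gauss sums which do not depend on $A$. The true contributions of $\pm x_0$ have the same shape. For if $t\equiv a\equiv0$ at a place over $p$, we can move $(t,a)$ to $(0,a')$ by the integral long root $\SL_2$, and invariance under the integral points of $N$ forces $b\equiv0$. Thus
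\[
O(f,r;\Phi^0)-\sum_e\kappa_e(r)=\epsilon_+\psi_1(Bx_0/2)+\epsilon_-\psi_1(-Bx_0/2),
\]
with $\epsilon_\pm$ independent of $(A,B)$.

Now let $(A,B)$ vary modulo $p$, with $\Delta$ a fixed nonresidue. By Lang's theorem these forms lie in one $\SL_2(\F_p)$-orbit, since Frobenius acts on the stabilizer $\Z/3\Z$ by inversion. By \eqref{E:M}, the left side is constant. For large $p$, at least three values of $B$ occur. Hence $\epsilon_\pm=0$.
\end{proof}

\subsection{\bf Hecke operators.}
Let $\iota^*$ be the homomorphism of spherical Hecke algebras dual to $\iota$.

\begin{prop}\label{P:hecke}
If $E\otimes\Q_p$ is not a field, then $\phi\,\Phi^0$ matches $\iota^*(\phi)W_0$ for every $\phi$ in the spherical Hecke algebra of $G(\Q_p)$.
\end{prop}

\begin{proof}
Here $\chi_p=1$. By \eqref{E:M} we may replace $f$ by $f_d=(0,1,0,d)$ with $d$ a unit, for which $\Delta=-d/3$. We compute with all $d\in\Z_p$. By \eqref{E:O},
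\[
O(f_d,r;\Phi)=|r|^{-1}\int_{F^2}\Phi(\delta r,\delta r',\tfrac12+\delta y)\,\psi(dr'/r)\,dr'dy .
\]
This depends only on the image of $\Phi$ in the space $\mathcal V$ of $(Y(F),\psi_{f_d})$-coinvariants. The group $J(F)$ is transitive on the triples $(\delta r,\delta r',\frac12+\delta y)$ with $(r,r')\neq0$. By Proposition \ref{P:theta}, $\mathcal V$ is the space of compactly supported sections of a line bundle on this orbit.

At a point with $r=0$, the stabilizer $N(F)$ acts by the character of the form
\[
\bigl(0,\ 1,\ 2y/r',\ (3y^2-\tfrac1{12})/r'^2\bigr).
\]
It follows that $\mathcal V^{J(\Z_p)}$ has a basis $\varepsilon_m$, $m\geq0$, where $\varepsilon_m$ is supported on $|y|\le\max(|r|,|r'|)=p^m$. By Lemma \ref{L:model}, we can normalize $\varepsilon_m$ to equal $1$ where $|r|=p^m$, and $\psi((3y^2-\frac1{12})/rr')$ where $|r'|=p^m$. The image of $\Phi^0$ is $\varepsilon_0$.

For $|r|=p^m$ we have $O(f_d,r;\varepsilon_m)=p^m$. For $|r|<p^m$, the substitution $y=\frac16+r'x$ gives
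\[
O(f_d,r;\varepsilon_m)=\frac{p^m}{|r|}\int_{\Z_p}\int_{|r'|=p^m}\psi\Bigl(\frac{x+r'(3x^2+d)}r\Bigr)\,dr'dx .
\]
Put $\sigma_m=\sum_{j\le m}p^{-j}\varepsilon_j$. The same integral over $|r'|<1$ vanishes when $|r|<1$, as one sees by translating $x$ by $r/p$. Summing over $j$, we obtain
\begin{equation}\label{E:sigma}
O(f_d,r;\sigma_m)=\sum_{x\in\Z_p/rp^m,\ 3x^2+d\equiv0}\psi(x/r)\qquad(|r|\le p^m),
\end{equation}
and $0$ for larger $r$. Comparing with \eqref{E:salie}, we see that $\sigma_m$ matches $W_m$ for every unit $d$.

Let $z$ be an element of the Bernstein center of $G(F)$ which acts as $\phi$ on spherical vectors. It preserves $\mathcal V^{J(\Z_p)}$. It remains to show that it acts there as $\iota^*(\phi)$, when $\sigma_m$ is identified with $W_m$.

Choose a unit $d$ with $-d/3$ a nonsquare. Then $O(f_d,\cdot)$ identifies the $(N(F),\psi_{f_d})$-coinvariants of $\Omega_p$ with $C_c^\infty(F^\times)$, so $z$ acts on this space. The image of $\sigma_m$ is the characteristic function $\one_m$ of $|r|=p^m$. By \eqref{E:M}, the map $\Phi\mapsto O(f_{p^2d},p\,\cdot\,;\Phi)$ also commutes with $z$. By \eqref{E:sigma}, it sends
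\[
\sigma_m\longmapsto\one_{m+1}+\one_m+p\,\one_{m-1},
\]
where the last term is omitted if $m=0$. This is the action of $1+T_p$ on $W_m$. So $z$ commutes with $T_p$. As the $W_m$ span the free module $\C[T_p]W_0$, the element $z$ acts as a polynomial in $T_p$.

To identify the polynomial, consider the vectors whose $Z(L_p)$-spectrum is a compact subset of $L_p^\times$. By means of $O(0,\cdot)$, their image in the Jacquet module $(\Omega_p)_{N(F)}$ is $C_c^\infty(F^\times)$. By \eqref{E:M}, the functional
\[
\xi\longmapsto\int\xi(r)|r|^{1/2-s}\,d^\times r
\]
transforms by $\delta_P^{1/2}|\det|^s$. The element $z$ acts on the Jacquet module through the Bernstein center of $M$. So it acts on $C_c^\infty(F^\times)$ by a convolution operator $z^\flat$, which multiplies this functional by $z(I(s))$.

Choose such vectors $\Phi$ and $\Phi'$, with images $\one_0$ and $z^\flat\one_0$. Then $z\Phi-\Phi'$ is killed by averaging over a compact subgroup of $N(F)$. Hence, for large $n$,
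\[
O(p^nf_d,\cdot\,;\Phi)=\one_0,\qquad O(p^nf_d,\cdot\,;z\Phi)=z^\flat\one_0 .
\]
By \eqref{E:M}, this says that $z\one_{2n}=z^\flat\one_{2n}$. Far from $m=0$, the operator $T_p$ multiplies the same functional by $p^{1/2+s}+p^{1/2-s}$, which is its eigenvalue on $i(|\cdot|^s)$. So the polynomial is $\iota^*(\phi)$.
\end{proof}

\section{\bf The Period Identity}

\subsection{\bf The geometric side.}
Let $\Phi=\otimes\Phi_v$ and $W=\otimes W_v$ match at every place. Put
\[
\varphi_W(g)=\sum_{\gamma\in U(\Q)\backslash H(\Q)}W(\gamma g),\qquad\mathcal P(\varphi)=\int_{T(\Q)\backslash T(\A)}\varphi(t)\chi(t)\,dt .
\]

\begin{prop}\label{P:geom}
We have $a_f(\theta_\Phi)=\mathcal P(\varphi_W)$.
\end{prop}

\begin{proof}
We show that both sides equal
\[
\sum_{r\in\Q^\times}\prod_vO(f,r;\Phi_v)+\sum_{e\in\Q,\ e^2=\Delta}\ \prod_vc_{e,v}.
\]
Expand $\theta$ along $Z(\A_L)$. Only the characters $t=\delta r$ with $r\in\Q$ contribute to $a_f$. For $r\neq0$, the $t$-th coefficient is the sum of the translates by $X(L)$ of the coefficient $(t,0,0)$. Integrating over $Y$ and unfolding over $X$ gives the product of the integrals \eqref{E:O}. For $r=0$, we get the coefficients of $\theta$ at the multiples of cubes with trace $f$. By \eqref{E:Ggerm} and the product formula, they give the second sum.

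On $H$, unfold over $U(\Q)\backslash H(\Q)/T(\Q)$. Representatives are the $d(1/r)$ and the $\gamma_e(0)$. Now use \eqref{E:Hgerm} and the product formula.
\end{proof}

\subsection{\bf The spectral side.}
Let $\pi$ be a cuspidal representation of $H$, or the Eisenstein representation $i(\mu)$ of a unitary Hecke character $\mu$. Let $\mathcal P_\pi(W)$ be the period of the $\pi$-component of $\varphi_W$. One-dimensional representations do not occur in $\varphi_W$. By local uniqueness, for a large finite set $\mathbb S$ of places,
\[
\mathcal P_\pi(W)=C^{\mathbb S}(\pi)\prod_{v\in\mathbb S}k_{\pi_v}(W_v).
\]
Here $k_{\pi_v}$ is the natural map $W_v\mapsto\varphi_v\in\pi_v$ followed by a toric functional. For $\pi_v=i(\mu_v)$, we take integration over $T(F)$ in the induced model. Then $k_{\mu_v}:=k_{i(\mu_v)}$ is nonzero, and holomorphic for $|{\rm Re}\,\mu_v|<\frac12$. By Hecke's unfolding, $C^{\mathbb S}(i(\mu))$ is a nonzero multiple of $L^{\mathbb S}(\frac12,\mu\otimes V_E)/|L^{\mathbb S}(1,\mu^2)|^2$.

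If $\Delta$ is not a square, let $\Sigma$ be the set of primes outside $\mathbb S$ which are inert in $K$. Otherwise, let it be the set of those which split completely in $E$. Proposition \ref{P:hecke} applies at every $p\in\Sigma$.

The Hecke operators at $\Sigma$ define a projection-valued measure on the space of families of Satake parameters. The functional $a_f$ is continuous for a Sobolev norm. Applying it to the projections of $\theta$, we obtain a complex measure $\nu_G$. In the same way, $\mathcal P$ and $\varphi_W$ give a measure $\nu_H$. By Propositions \ref{P:hecke} and \ref{P:geom} and the Stone--Weierstrass theorem,
\begin{equation}\label{E:measures}
\nu_G=\iota_*\nu_H .
\end{equation}

One modification is needed when $\Delta$ is a square, since $T$ is then split. In that case we first apply, at one $p\in\Sigma$, a Hecke operator $\phi$ with
\[
\iota^*(\phi)=(T_p-p-1)(T_p+2p+2).
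\]
Such a $\phi$ comes from the standard character of $G_2(\C)$. It multiplies the terms to be compared below by the same nonzero number. The functional $\varphi\mapsto\mathcal P((T_p-p-1)\varphi)$ is continuous for a Sobolev norm, because the integral of the constant term telescopes, as in the Manin--Drinfeld argument. On Eisenstein series it yields the usual regularized period.

\begin{lemma}\label{L:separate}
Let $\pi$ be cuspidal and non-dihedral, or $\pi=i(\mu)$ with $\mu$ outside a countable set. Suppose that $\pi'$ is cuspidal or Eisenstein, and that $\pi'_p\cong\pi_p$ for $p\in\Sigma$. Then $\pi'=\pi$, unless $E$ is a cyclic field, $\pi=i(\mu)$ and $\pi'=i(\mu\chi_E^{\pm1})$.
\end{lemma}

\begin{proof}
If $\Delta$ is not a square, then $\pi\boxplus(\pi'\otimes\eta)$ and $\pi'\boxplus(\pi\otimes\eta)$ agree almost everywhere. The claim follows from the uniqueness of isobaric decompositions. If $\Delta$ is a square, the base changes to $E$ agree at almost all primes of degree one, so they agree by the Rankin--Selberg method. For cuspidal $\pi$, a nontrivial cubic twist is excluded by the central character.
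\end{proof}

\subsection{\bf The continuous spectrum.}
Let $\mathcal E(\cdot,\mu)$ be the Eisenstein series on $I(\mu)$. Define $\theta_\mu\in I(\mu)$ by $\langle\theta_\mu,\phi\rangle=\langle\theta,\mathcal E(\phi,\mu)\rangle$. By \eqref{E:growth}, the map $\Phi\mapsto\theta_\mu$ is well defined, $G(\A)$-equivariant and continuous in $\mu$.

\begin{prop}\label{P:eis}
Suppose that $\Delta$ is not a square. There is an absolute constant $c_0>0$ such that, for all unitary $\mu$,
\begin{equation}\label{E:eis}
\mathcal P_{i(\mu)}(W)=c_0\,a_f(\mathcal E(\theta_\mu,\mu)).
\end{equation}
\end{prop}

\begin{proof}
We compare the non-atomic parts of \eqref{E:measures} on the image of $\iota$, using Langlands' spectral decomposition. The discrete spectra give atoms.

At a prime $p\in\Sigma$, the image of $\iota$ is a curve in the space of Satake parameters. A continuous family for $G$ gives this curve measure zero unless it is contained in it. A family contained in the curve is induced from $M$, and the inducing representation has Satake parameters of ratio $p^{\pm1}$. That representation is therefore a character. So only the families $\mathcal E(\cdot,\mu)$ contribute.

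By Lemma \ref{L:separate}, the parameters at $\Sigma$ determine almost every pair $\mu^{\pm1}$. So the two densities agree almost everywhere, and then everywhere by continuity.
\end{proof}

This gives local information at every place, including those where $E$ remains a field.

\begin{prop}\label{P:local}
Let $f$ be any normal form, $v$ any place, and $\mu$ a character of $F^\times$ with $|{\rm Re}\,\mu|<\frac12$. If $W$ matches $\Phi\in\Omega_v$, then $k_\mu(W)$ depends only on $\Phi$. Denote it by $k_\mu(\Phi)$.
\vskip 5pt
\noindent (i) We have $k_\mu(z\Phi)=z(I(\mu))\,k_\mu(\Phi)$ for $z$ in the Bernstein center, or in the center of the enveloping algebra if $v=\infty$.
\vskip 5pt
\noindent (ii) We have $k_\mu(q\Phi)=0$ if $q$ lies in the Hecke algebra, or in the enveloping algebra, and annihilates $I(\mu|\cdot|^s)$ for all $s$.
\end{prop}

\begin{proof}
Replace $(A,B)$ by a $v$-adically close rational pair for which $\Delta$ is not a square in $\Q$. By \eqref{E:M}, this does not change the local assertion. A unitary $\mu$ is a component of a Hecke character. By Proposition \ref{P:transfer}, we can choose matching data at the other places whose factors $k$ are nonzero.

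Now twist by $|\cdot|^s$ with $s\in i\R$. For $s$ outside a discrete set, \eqref{E:eis} expresses $k_{\mu|\cdot|^s}(W)$ as the value of $\mathcal J_f$ on the image of $\Phi$ under a $G(F)$-map $\Omega_v\to I(\mu|\cdot|^s)$. This gives all the assertions for these $s$. They extend by analytic continuation.
\end{proof}

\subsection{\bf Main result.}\label{SS:general}

\begin{thm}\label{T:identity}
For every normal form $f$ and all matching $\Phi$ and $W$, the identity \eqref{E:eis} holds. Moreover, for every non-dihedral cuspidal $\tau$,
\[
a_f(\theta_\tau)=\mathcal P_\tau(W).
\]
\end{thm}

\begin{proof}
If $\Delta$ is a square, the proof of Proposition \ref{P:eis} still applies, except that for a cyclic field it gives \eqref{E:eis} summed over the three characters $\mu\chi_E^j$. By Proposition \ref{P:local}(i), the Bernstein center at a prime inert in $E$ separates the three terms on both sides, for almost every $\mu$.

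Let $\theta'$ be the projection of $\theta$ to the eigenspace with parameters $\iota(\tau_p)$ for $p\in\Sigma$. By \eqref{E:measures} and Lemma \ref{L:separate}, $a_f(\theta')=\mathcal P_\tau(W)$. By Proposition \ref{P:local}(i), applying Hecke operators at the other primes outside $\mathbb S$ multiplies this number by their values at $\iota(\tau)$. So the measure defined by $a_f$ and $\theta'$ at those primes is concentrated at $\iota(\tau)$. Letting $\mathbb S$ increase, we get $a_f(\theta_\tau)=\mathcal P_\tau(W)$.
\end{proof}

The $\tau$-components of the $\varphi_W$, for $W$ of compact support modulo $U$, are dense in the smooth vectors of $\tau$. So Theorem \ref{T:period} follows from Theorem \ref{T:identity} and Proposition \ref{P:transfer}.

For any other rational $f$ with $D(f)\ne0$, we fix $m\in M(\Q)$ and a normal form $f'$ with $f=f'^m$. We say that $W$ matches $\Phi$ for $f$ if it matches $m\Phi$ for $f'$. Since $a_f(\theta_\Phi)=a_{f'}(\theta_{m\Phi})$, the results above hold for $f$.

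\section{\bf The Real Place}

Let $F=\R$ and $D(f)>0$. For $z$ in the center of $\mathcal U(\mathfrak g)$, let $z'$ be the polynomial in the Casimir operator of $H$ with $z'(i(\mu))=z(I(\mu))$. Let $\mathfrak I\subset\mathcal U(\mathfrak g)$ be the common annihilator of the $I(\mu)$.

\begin{lemma}\label{L:casimir}
If $W$ matches $\Phi$, then $z'W$ matches $z\Phi$. If $q\in\mathfrak I$, then $0$ matches $q\Phi$.
\end{lemma}

\begin{proof}
The operator $z'$ acts on orbital integrals as a differential operator in $r$. Let $R(\Phi)$ be either $O(f,\cdot\,;z\Phi)-z'O(f,\cdot\,;\Phi)$ or $O(f,\cdot\,;q\Phi)$.

For $\xi\in C_c^\infty(\R^\times)$, let $\Phi_\xi$ be the convolution of $\Phi$ along a line in $Z(\C)$ which multiplies orbital integrals by $\xi$. The adjoint action of this line is unipotent. So
\[
R(\Phi_\xi)=\sum_jR_j\,\xi^{(j)}
\]
for finitely many smooth functions $R_j$, with $R_0=R(\Phi)$.

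On functions of compact support in $\R^\times$, the functional $k_{|\cdot|^s}$ is integration against a function $K_s(r)$. Up to a power of $|r|$, this is the Fourier transform of $|x^2-\Delta|^{-1/2-s}$ at $1/r$. It is an even nonzero eigenfunction of the Casimir equation, so the $K_s$ span an infinite-dimensional space on every interval. By Proposition \ref{P:local}, they all satisfy $\sum_j(-1)^j(R_jK_s)^{(j)}=0$. Hence every $R_j$ vanishes.
\end{proof}

We use the following facts on the irreducible representations of $G(\R)$ with the infinitesimal character of $\pi_k$, where $k>2$.
\begin{itemize}
\item There are thirteen of them. One is finite-dimensional, two have Gelfand--Kirillov dimension $6$, and the rest form two Harish-Chandra cells of five elements. Each of these cells is a chain in the $W$-graph, with descent sets alternately $\{\alpha\}$ and $\{\beta\}$, and contains one discrete series representation. This is the standard table for split $G_2$, as given by the algorithm and software of \cite{AdC}.
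\item The unitary ones are the modules $A_{\mathfrak q}(\lambda)$ with $\lambda=(k-2)\beta_0$, by \cite{SR}. These are the three discrete series and one module with Levi root $\alpha$. The last is adjacent to the non-generic discrete series other than $\pi_k$. So $\pi_k$ is the only unitary member of its cell.
\end{itemize}

\begin{prop}\label{P:real}
Let $k>2$, and let $\pi$ be an irreducible unitary representation of $G(\R)$ with the infinitesimal character of $\pi_k$. If $\mathfrak I$ annihilates $\pi$ and $\Hom_N(\pi,\psi_f)\neq0$, then $\pi\cong\pi_k$.
\end{prop}

\begin{proof}
The algebra $\mathcal U(\mathfrak g)/\mathfrak I$ embeds in a one-parameter family of rings of differential operators on $P\backslash G$. So its Gelfand--Kirillov dimension is at most $11$, and $\pi$ lies in one of the two cells. It suffices to show that no member of the cell not containing $\pi_k$ has a $\psi_f$-functional.

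First, the existence of a functional is constant on each cell. Let $\sigma$ and $\sigma'$ be adjacent, say with descent sets $\{\beta\}$ and $\{\alpha\}$. Let $\Psi_\alpha$ and $\Psi_\beta$ be the wall-crossing functors. The middle layer of $\Psi_\alpha\sigma$ is semisimple \cite{Vo} and contains $\sigma'$, while $\Psi_\beta\sigma=0$. So $\Psi_\beta\Psi_\alpha\sigma$ has $\Psi_\beta\sigma'$ as a summand, and $\sigma'$ is a quotient of $\sigma\otimes V$ for some finite-dimensional $V$. Filtering $V$ by an $N$-stable flag, we see that a functional on $\sigma'$ produces one on $\sigma$. The roles of $\sigma$ and $\sigma'$ are symmetric.

Next, let $I=I(\sgn^k|\cdot|^{k-1/2})\supset\pi_k$, where the Jacquet integrals converge absolutely. We claim that $\mathcal J_f$ is nonzero on $\pi_k$. Otherwise $\mathcal J_{f'}$ vanishes on $\pi_k$ for all $f'$ with $D(f')\ne0$. By Fourier inversion, $\int_Z\phi(w_0z)\,dz=0$ for all $\phi\in\pi_k$. The restriction of $\phi$ to the $\SL_2$ of $\beta_0$ then lies in the kernel of the standard intertwining operator, whose weights have absolute value at least $2k+2$. The weights on the lowest $K$-type have absolute value at most $2k$. So all vectors in this $K$-type vanish at $1$, which is impossible.

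Finally, $I/\pi_k$ is infinite-dimensional, since it carries $\mathcal J_{f'}$ for $D(f')<0$. Choose a submodule $I_0\supset\pi_k$ of finite codimension such that $I_0/\pi_k$ has an infinite-dimensional irreducible quotient $\sigma$. A $\psi_f$-functional on $\sigma$ would lift to $I_0$. It would then extend to $I$, because finite-dimensional modules have no $\psi_f$-twisted homology. Being a multiple of $\mathcal J_f$ which vanishes on $\pi_k$, it would be zero. Thus $\sigma$ has no functional. It therefore lies in the other cell, and the proposition follows.
\end{proof}

\section{\bf The Conjecture of Gross}

In this section $f$ runs over integral forms attached to the maximal orders of totally real \'etale cubic algebras $E$, so that $D(f)=D_E$. Let $f_*=xy(x+y)$ be the form of $\Z^3$. Choose $m_f\in M(\R)$ with $f^{m_f}=f_*$. Then $|\det m_f|=D_E^{-1/2}$. All global $L$-functions are finite Euler products.

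\subsection{\bf Eisenstein series.}
Put
\[
b(s)=\zeta(s+\tfrac32)\,\zeta(2s+1)\,\zeta(3s+\tfrac32),
\]
and let $\phi^0\in I(s)$ be the normalized spherical vector. For almost all $p$, the next lemma is proved in \cite{JR,Xi}. We need it at every prime.

\begin{lemma}\label{L:JR}
For every $p$, we have $\mathcal J_f(\phi_p^0)=L_p(s+\frac12,V_E)/b_p(s)$.
\end{lemma}

\begin{proof}
Let $R_{f,p}(s)$ be the ratio of the left side to the right side. It is rational in $p^{-s}$, holomorphic for ${\rm Re}\,s>-\frac12$, and tends to $1$ as ${\rm Re}\,s\to\infty$. It equals $1$ for almost all $p$. For $\phi=\phi_\infty\otimes\phi^0$,
\begin{equation}\label{E:JR}
a_f(\mathcal E(m_f\phi,s))=\mathcal J_{f_*}(\phi_\infty)\,D_E^{\,s/2-3/4}\,\frac{L(s+\frac12,V_E)}{b(s)}\prod_pR_{f,p}(s).
\end{equation}
Apply the functional equations of $\mathcal E$, of $\zeta$, and of $L(s,V_E)$, whose conductor is $D_E$. They show that $\prod_pR_{f,p}(s)/R_{f,p}(-s)$ is independent of $f$. Its zeros and poles are real, since the archimedean intertwining operator is holomorphic and invertible off the real axis.

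The periods $2\pi i/\log p$ are pairwise incommensurable. So each factor $R_{f,p}(s)/R_{f,p}(-s)$ is a monomial in $p^{-s}$. Hence $R_{f,p}$ has no poles. It is thus a polynomial in $p^{-s}$, of some degree $n_{f,p}\ge0$, and $\prod_pp^{n_{f,p}}$ is independent of $f$. It remains to show that $n_{f_*,p}=0$.

Let $\phi\in I(s)$ be supported on $Pw_0N(\Z_p)$, with $\phi(w_0n)=\psi_{f_*/p}(n)$. By the remark in \S\ref{SS:dps}, applied over $\F_p$, it spans the space of $\psi_{f_*/p}$-equivariant functions on $P(\F_p)\backslash G(\F_p)$. So the standard intertwining operator multiplies it by a scalar $\lambda(s)$, which is bounded as ${\rm Re}\,s\to\infty$. Since $\mathcal J_{f_*/p}(\phi)=1$, this scalar is the factor in the functional equation of $\mathcal J_{f_*/p}$. Translating by the center of $M$, we find that the factor for $\mathcal J_{f_*}$ is $p^{4s}\lambda(s)$.

Evaluating that functional equation on $\phi_p^0$ shows that $\mathcal J_{f_*}(\phi_p^0)$ has degree at most $4$ in $p^{-s}$. The polynomial $\zeta_p(s+\frac12)^2/b_p(s)$ already has degree $4$.
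\end{proof}

\subsection{\bf Spherical test vectors.}

\begin{lemma}\label{L:test}
Take $f=f_*$. For every prime $p$ and every unitary unramified $\mu$, the functional $k_\mu$ is nonzero on $\Omega_p^{G(\Z_p)}$.
\end{lemma}

\begin{proof}
The functions $g\mapsto k_\mu(g\Phi)$ form a nonzero submodule of $\Ind_N^G\psi_f$. By Proposition \ref{P:local}(i), the Bernstein center acts on it as on $I(\mu)$. So it has an irreducible submodule, which is a constituent of $I(\mu)$ or of $\Ind_P^G({\rm st}_\mu)$. Both of these are irreducible, by results of Mui\'c recalled in \cite[\S3]{GS1}.

The second contains the Steinberg representation of $G(\F_p)$, which occurs in no $I(s)$. It is therefore excluded by Proposition \ref{P:local}(ii). So the submodule is $I(\mu)$, embedded by $\mathcal J_f$. By Lemma \ref{L:JR}, its spherical vector does not vanish at $1$.
\end{proof}

\subsection{\bf Waldspurger's formula.}
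Let $\pi$ be cuspidal or Eisenstein, and tempered at every place. Let $\varphi_v\in\pi_v$ be the local component of $W_v$, formed with the inner product of the Kirillov model. Put
\[
\alpha_v(\pi_v)=L(1,\eta_v)\int_{T(F)}\langle\pi_v(t)\varphi_v,\varphi_v\rangle\,\chi(t)\,dt .
\]
For unramified data, this is $L_p(\frac12,\pi\otimes V_E)$ times a positive factor depending only on $\pi_p$. For unramified $\pi_p$ and arbitrary $W_p$, let $\alpha_p^\natural(\pi_p)$ be the quotient of $\alpha_p(\pi_p)$ by the same product. It is continuous in $\pi_p$, and identically $1$ for almost all $p$.

\begin{lemma}\label{L:wald}
Suppose that $\pi$ is unramified at all primes, and is either cuspidal or $i(|\cdot|^s)$ with $s\neq0$. There is a constant $c(\pi)>0$, independent of $f$ and $W$, such that
\[
|\mathcal P_\pi(W)|^2=c(\pi)\,L(\tfrac12,\pi\otimes V_E)\,\alpha_\infty(\pi_\infty)\prod_p\alpha^\natural_p(\pi_p).
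\]
\end{lemma}

\begin{proof}
For cuspidal $\pi$ and a field $K$, this is Waldspurger's formula \cite{Wd}. Our measure gives $T(\Q)\backslash T(\A)$ twice the value at $1$ of the completed $L$-function of $\eta$, so no further factor depending on $K$ occurs. For split $K$, Hecke's integral and the Rankin--Selberg formula for the norm give the same formula, with the same constant.

For Eisenstein $\pi$, the period is the product of the local integrals $\int_{T(F)}\varphi_v\chi\,dt$ in the induced model. The inner product there is $\int_F|\varphi_v(w_Hu(x))|^2dx$, which agrees with the Kirillov norm. By \eqref{E:bruhat}, it equals $L(1,\eta_v)^{-1}\int_{T(F)}|\varphi_v|^2dt$. Hence $|\int_{T(F)}\varphi_v\chi\,dt|^2=\alpha_v(\pi_v)$.
\end{proof}

\subsection{\bf Proof of Theorem \ref{T:gross}.}
The representation $\tau$ is non-dihedral, and it is tempered by Deligne's theorem. Choose vectors $\Phi_p$ fixed by $G(\Z_p)$, almost all equal to $\Phi^0$, such that $k_{\tau_p}(\Phi_p)\neq0$ for the form $f_*$. This is possible by Lemma \ref{L:test} and Proposition \ref{P:unit}. Let $\Phi=\Phi_\infty\otimes\bigotimes_p\Phi_p$, with $\Phi_\infty$ arbitrary for now.

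For each $f$, choose $W^f$ matching $m_f\Phi$. By \eqref{E:M}, we may take $W^f_\infty$ to be a scalar multiple of a right translate of $W^{f_*}_\infty$, by an element conjugating one torus to the other. Its factor $\alpha_\infty$ is then $b_f\,\alpha^*_\infty$, where $\alpha_\infty^*$ is the factor for $f_*$ and $b_f>0$ depends only on $f$. For a family $(\pi_p)$ of tempered unramified representations, put
\[
\mathcal B_f((\pi_p))=D_E^{3/2}\,b_f\prod_p\alpha_p^\natural(\pi_p).
\]
This is a continuous function of finitely many Satake parameters, and it does not involve $\Phi_\infty$. Lemma \ref{L:wald} becomes
\begin{equation}\label{E:B}
|\mathcal P_\pi(W^f)|^2=c(\pi)\,\alpha^*_\infty(\pi_\infty)\,\mathcal B_f(\pi)\,D_E^{-3/2}\,L(\tfrac12,\pi\otimes V_E).
\end{equation}

First take $\pi=i(|\cdot|^s)$ with $s\in i\R$, and choose $\Phi_\infty$ so that $\alpha_\infty^*(\pi_\infty)$ is not identically zero in $s$. The vector $\theta_{|\cdot|^s}$ is spherical at every prime. By \eqref{E:eis}, \eqref{E:JR} and Lemma \ref{L:JR}, the left side of \eqref{E:B} is $D_E^{-3/2}|L(s+\frac12,V_E)|^2$ times a function of $s$ alone. So the $\mathcal B_f$ all agree on the families $(p^{-s})_p$. These are dense, by Kronecker's theorem. Hence $\mathcal B_f$ is independent of $f$. By our choice of the $\Phi_p$, its value at $\tau$ is nonzero.

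Now take $\pi=\tau$, and use Proposition \ref{P:transfer} to choose $\Phi_\infty$ with $\alpha_\infty^*(\tau_\infty)\ne0$. Theorem \ref{T:identity} gives a constant $C>0$ such that, for all $f$,
\begin{equation}\label{E:final}
|a_f(m_f\theta_\tau)|^2=C\,D_E^{-3/2}\,L(\tfrac12,\tau\otimes V_E).
\end{equation}

It remains to extract a modular form. Let $\mathcal H$ be the closure in $L^2_\tau$ of the $G(\widehat\Z)$-fixed vectors of $\Theta(\tau)$. These vectors form a $G(\R)$-stable subspace, so they are dense in the space $\mathcal H^\infty$ of smooth vectors \cite{Po}. By Theorem \ref{T:identity}, Proposition \ref{P:local} and Lemma \ref{L:casimir}, each $a_f$ has the following properties on this subspace, and hence on $\mathcal H^\infty$:
\begin{itemize}
\item it is a Hecke eigenfunctional with parameter $\iota(\tau_p)$, for every $p$;
\item it has the infinitesimal character of $I(k-\frac12)$, which is that of $\pi_k$;
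\item it vanishes on $\mathfrak I\,\mathcal H^\infty$.
\end{itemize}
Decompose $\mathcal H$ into irreducible summands under $G(\R)$ and the Hecke algebras. By Proposition \ref{P:real}, all the $a_f$ vanish on a summand unless it is a copy of $\pi_k$ with parameter $\iota(\tau_p)$ for every $p$. There are finitely many such copies, say $\mathcal F_j:\pi_k\to\mathcal H$. They are cuspidal, because they are square-integrable and $\pi_k$ is tempered \cite{W1}.

Let $\sum_j\mathcal F_j(\phi_j)$ be the component of $\theta_\tau$ in their sum, and put
\[
\mathcal F=C^{-1/2}\sum_j\lambda_{f_*}(\phi_j)\,\mathcal F_j .
\]
This form satisfies (i). By \eqref{E:lambda},
\[
|a_f(m_f\theta_\tau)|=C^{1/2}\,D_E^{-(k+1)/2}\,|c_f(\mathcal F)|.
\]
Together with \eqref{E:final}, this gives (ii). \qed

\end{document}
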